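\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ku}{\mathbf k}
\newcommand{\Z}{\mathbb Z}
\newcommand{\I}{\mathbb I}
\newcommand{\ot}{\otimes}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
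\newcommand{\dpn}{\widetilde{\mathcal B}}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\bq}{\mathfrak q}
\newcommand{\bG}{\mathbf G}
\newcommand{\bB}{\mathbf B}
\newcommand{\bP}{\mathbf P}
\newcommand{\bL}{\mathbf L}
\newcommand{\bN}{\mathbf N}
\newcommand{\bT}{\mathbf T}
\newcommand{\yd}[1]{{}^{#1}_{#1}\mathcal{YD}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\co}{co}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\BrPic}{BrPic}
\DeclareMathOperator{\FPdim}{FPdim}
\DeclareMathOperator{\GKdim}{GKdim}
\newcommand{\iEnd}{\underline{\End}}

\begin{document}

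\title[The reductive group of a Nichols algebra]{The reductive group and the divided powers of a finite-dimensional Nichols algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cB(V)$ be a finite-dimensional Nichols algebra over a semisimple Hopf algebra $K$, not necessarily of diagonal type, and let $D$ be the Drinfeld double of $\cB(V)\# K$. We prove that the braided category $\Rep D$ determines the category of Yetter-Drinfeld modules over $K$ and, up to the Weyl groupoid, the object $V$. We also prove that the group of braided autoequivalences of $\Rep D$ has reductive identity component. This provides every such $\cB(V)$ with a Lusztig algebra, a quantum Frobenius map onto the enveloping algebra of a reductive Lie algebra, and a Steinberg tensor product theorem. The proofs use no classification of Nichols algebras.
\end{abstract}

\maketitle

\section{Introduction}

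The base field $\ku$ is algebraically closed of characteristic zero. Consider a simple Lie algebra $\mathfrak a$ and a root of unity $q$ of suitable odd order. The small quantum group $\mathfrak u_q(\mathfrak a)$ is built from a finite-dimensional Nichols algebra and a finite abelian group. It nevertheless has a continuous symmetry, which shows up in three ways:
\begin{itemize}[leftmargin=*]\renewcommand{\labelitemi}{$\circ$}
\item Lusztig's divided power algebra is an extension of $U(\mathfrak a)$ by $\mathfrak u_q(\mathfrak a)$, through the quantum Frobenius map \cite{L2}.
\item Its simple modules factor into a simple $\mathfrak u_q(\mathfrak a)$-module and a simple $\mathfrak a$-module \cite{L1}.
\item The adjoint group of $\mathfrak a$ acts on $\Rep\mathfrak u_q(\mathfrak a)$ \cite{ArG}, and is the identity component of the group of braided autoequivalences \cite{DEN}.
\end{itemize}

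One would like to know whether this is a feature of all finite-dimensional Nichols algebras. For a Nichols algebra $\cB_\bq$ of diagonal type, the following is known.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item Andruskiewitsch, Angiono and Rossi Bertone \cite{AAR1} studied the Lusztig algebra $\cL_\bq$, dual to the distinguished pre-Nichols algebra $\dpn_\bq$ of \cite{An2}, and a double $\cU_\bq$ of it.
\item Under a condition on $\bq$, the algebra $\cL_\bq$ is an extension of an enveloping algebra $U(\n_\bq)$ by $\cB_\bq$, and $\n_\bq$ is zero or the positive part of a semisimple Lie algebra \cite{AAR2}.
\item When $\bq$ lies in a one-parameter family, specialization gives Poisson orders \cite{AAY} and divided power algebras in the style of Lusztig \cite{AV}.
\end{enumerate}
These results rest on the classification in \cite{H} and the relations in \cite{An1}. So they say nothing about Nichols algebras over non-abelian groups, such as those of Fomin and Kirillov.

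Here we treat all finite-dimensional Nichols algebras over all semisimple Hopf algebras. A \emph{datum} is a pair $(K,V)$, where $K$ is a semisimple Hopf algebra, $V\in\yd K$ and $\dim\cB(V)<\infty$. We write $\cC_V$ for the category of finite-dimensional comodules over $\cB(V)\#K$, and $D_V$ for the Drinfeld double, so that $\Rep D_V\simeq\cZ(\cC_V)$. Our first result is the analogue of the theorem that a semisimple Lie algebra determines its root system.

\begin{theorem}\label{thm:iso}
For two data $(K,V)$ and $(K',V')$, the following are equivalent.
\begin{enumerate}[label=\rm(\roman*)]
\item $\Rep D_V$ and $\Rep D_{V'}$ are equivalent braided tensor categories.
\item $\cC_V$ and $\cC_{V'}$ are Morita equivalent.
\item There are an iterated reflection $W$ of $V$ and a braided equivalence $F:\yd K\to\yd{K'}$ such that $F(W)\simeq V'$.
\end{enumerate}
\end{theorem}

In particular we obtain the classification, up to Morita equivalence, of the finite-dimensional pointed Hopf algebras with abelian group (Corollary \ref{cor:pointed}).

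In Section \ref{sec:lusztig} we attach to each datum a unipotent group $\bN_V$, with Lie algebra $\n_V$. We also construct a post-Nichols algebra $\cL(V)$, which is an extension
\[
\cB(V)\hookrightarrow\cL(V)\twoheadrightarrow U(\n_{V^*}).
\]
Our main result says that $\bN_V$ and $\bN_{V^*}$ are the two halves of a reductive group.

\begin{theorem}\label{thm:reductive}
Let $(K,V)$ be a datum and let $\bG=\Aut^{\rm br}(\Rep D_V)\simeq\BrPic(\cC_V)$. Then $\bG^\circ$ is reductive. It has opposite parabolic subgroups $\bN_V\rtimes\bL$ and $\bN_{V^*}\rtimes\bL$, where $\bL$ is the quotient of $\Aut V$ by a finite subgroup. Thus
\[
\g:=\Lie\bG=\n_{V^*}\oplus\End V\oplus\n_V
\]
is a reductive Lie algebra, whose rank is the length of $V$.
\end{theorem}

Here $\Aut V$ and $\End V$ are taken in $\yd K$. The first two features of the small quantum group now extend as well.

\begin{theorem}\label{thm:frobenius}
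There is a noetherian Hopf algebra $\cU(V)\supset D_V$, with $\GKdim\cU(V)=\dim\g$, having the following properties.
\begin{enumerate}[label=\rm(\alph*)]
\item There is a surjective Hopf algebra map $\Fr:\cU(V)\to U(\g)$ with kernel $D_V^+\,\cU(V)=\cU(V)D_V^+$.
\item Each simple $D_V$-module $M$ extends to a $\cU(V)$-module $\widetilde M$. Once these extensions are chosen, $(M,E)\mapsto\widetilde M\ot\Fr^*E$ is a bijection from pairs of a simple $D_V$-module and a simple $\g$-module to simple $\cU(V)$-modules, all up to isomorphism.
\end{enumerate}
\end{theorem}

Over abelian groups, the roots of $\g$ are read off from the defining relations (Corollary \ref{cor:roots}). For the Fomin-Kirillov algebras of dimensions $12$, $576$ and $8294400$ we find $\g=\mathfrak{sl}_2$.

As far as we know, Theorem \ref{thm:reductive} was available only for particular families, notably small quantum groups \cite{DEN} and bosonized exterior algebras \cite{BN}. Our argument imitates the theory of Borel subgroups. We show that any Morita equivalence between two categories $\cC_V$ can be moved by reflections into general position, where it can be described completely (Theorem \ref{thm:factor}). This forces the stabilizer of $\cC_V$ in $\bG$ to be parabolic. A group with two parabolic subgroups whose intersection is reductive is itself reductive.

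\begin{remark}
That reflections do not change the category of Yetter-Drinfeld modules is due to Heckenberger and Schneider \cite{HS} and to Barvels, Lentner and Schweigert \cite{BLS}. This is the substance of (iii)$\Rightarrow$(i) in Theorem \ref{thm:iso}; the converse is what we add. Lentner and Priel \cite{LP} proposed to decompose Brauer-Picard groups using autoequivalences and partial dualizations, and Theorem \ref{thm:factor} is a decomposition of this kind. The use of the socle filtration of a comodule algebra comes from Mombelli \cite{Mo}.
\end{remark}

Section \ref{sec:prelim} collects the facts on module categories that we need. In Section \ref{sec:reflections} we recast reflections as Morita equivalences. Section \ref{sec:lusztig} constructs $\bN_V$ and $\cL(V)$. Theorems \ref{thm:iso} and \ref{thm:reductive} are proved in Section \ref{sec:morita}. Section \ref{sec:dpa} contains the proof of Theorem \ref{thm:frobenius} and the examples.

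\section{Preliminaries and conventions}\label{sec:prelim}

\subsection{Conventions}
Given a datum $(K,V)$, we put $\cB=\cB(V)=T(V)/\cJ$ and $H=\cB\#K$, with projection $\pi:H\to K$. The Hopf algebra $K$ is cosemisimple and involutory, and $\yd K$ is semisimple. The fusion category $\cS$ of finite-dimensional left $K$-comodules is the subcategory of semisimple objects of $\cC_V$. The map $\pi$ gives a tensor functor $\cC_V\to\cS$, also denoted $\pi$. We identify $\cZ(\cS)$ with $\yd K$, with half-braidings $p\ot v\mapsto p_{(-1)}\cdot v\ot p_{(0)}$. Primes refer to a second datum $(K',V')$.

A Yetter-Drinfeld module is \emph{trivial} if it is a sum of copies of the unit object $\ku$. A trivial summand of $V$ would generate a polynomial algebra in $\cB$, so
\begin{equation}\label{eq:notrivial}
\Hom(V,\ku)=0=\Hom(\ku,V)\quad\text{in }\yd K.
\end{equation}

We fix a decomposition $V=\bigoplus_{i\in\I}V_i$ into simple objects, $\I=\{1,\dots,\theta\}$. We grade $H$ by $\Z^\theta$, putting $V_i$ in degree $\alpha_i$, the $i$-th basis vector. The torus $\bT=\Hom(\Z^\theta,\ku^\times)$ is then a maximal torus of $\Aut V$, which is a product of general linear groups.

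A \emph{pre-Nichols algebra} of $V$ is a quotient of $T(V)$ by a graded Hopf ideal in $\yd K$ contained in $\cJ$. The graded duals of the pre-Nichols algebras of $V^*$ are the \emph{post-Nichols algebras} of $V$.

\subsection{The socle filtration}
Let $P\in\cC_V$ have coaction $\rho$. Its socle filtration is $P_n=\rho^{-1}\big((\cB^{\le n}\#K)\ot P\big)$. For $s\in\cS$ we have $(s\ot P)_n=s\ot P_n$ and $(P\ot s)_n=P_n\ot s$. The injective hull of $P$ is $H\square_KP_0\simeq\cB\ot P_0$. Hence
\begin{equation}\label{eq:hull}
\dim P\le\dim\cB\cdot\dim P_0,\quad\text{with equality if and only if $P$ is injective.}
\end{equation}

The coaction induces an embedding $\gr P\to\cB\ot P_0$. In degree one we get a map
\[
\kappa:P_1\to V\ot P_0,\qquad\ker\kappa=P_0.
\]
If $A$ is an algebra in $\cC_V$, then $\gr A$ is a subalgebra of the braided tensor product $\cB\,\underline\ot\,A_0$. Let $P$ be an $A$-bimodule in $\cC_V$, and take $p\in P_0$ and $a\in A_1$ with $\kappa(a)=\sum v\ot a'$. Then
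\begin{equation}\label{eq:kappa}
\kappa(ap)=\sum v\ot a'p,\qquad\kappa(pa)=\sum p_{(-1)}\cdot v\ot p_{(0)}a'.
\end{equation}

\subsection{Module categories}
Our reference is \cite{EGNO}. Unless stated otherwise, module categories over a finite tensor category $\cC$ are left, exact and indecomposable. If $X\ne0$ is an object of such a category $\cM$ and $A=\iEnd(X)$, then $\cM\simeq\cC_A$, the category of right $A$-modules in $\cC$, with $X$ corresponding to $A$.

A \emph{Morita equivalence from $\cC'$ to $\cC$} is an invertible $(\cC,\cC')$-bimodule category. It amounts to a module category $\cC_A$ together with a tensor equivalence $\cC'\simeq{}_A\cC_A$. It takes module categories over $\cC'$ to module categories over $\cC$. The classes of Morita equivalences from $\cC$ to itself form the group $\BrPic(\cC)$. We use the following facts.

\begin{enumerate}[label=(M\arabic*),leftmargin=*]
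\item\label{M1} The functor $Y\mapsto Y\ot A$ is a braided equivalence $\cZ(\cC)\to\cZ({}_A\cC_A)$ \cite{S2}. Moreover $\FPdim{}_A\cC_A=\FPdim\cC$ \cite[\S7.16]{EGNO}.
\item\label{M2} Finite tensor categories with braided equivalent centers are Morita equivalent \cite[\S8.12]{EGNO}. The map $\BrPic(\cC)\to\Aut^{\rm br}(\cZ(\cC))$ given by \ref{M1} is an isomorphism \cite{DN}. Hence every braided equivalence of centers comes from a Morita equivalence.
\item\label{M3} A fusion category has finitely many module categories and finitely many tensor autoequivalences, up to equivalence \cite{ENO}.
\item\label{M4} If there is a surjective tensor functor $\cC\to\cC'$, then $\FPdim\cC\ge\FPdim\cC'$. In case of equality the functor is an equivalence \cite[\S6.3]{EGNO}.
\end{enumerate}

\begin{lemma}\label{lem:ss}
Let $\cM$ be any finite left or right $\cS$-module category, not necessarily exact. Then the action of $\cS$ preserves the semisimple objects of $\cM$.
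\end{lemma}

\begin{proof}
By symmetry we treat left modules. Write $\cM=\cS_C$, with $C$ a finite-dimensional $K$-comodule algebra. As $K$ is involutory and the characteristic is zero, the Jacobson radical $J$ of $C$ is a subcomodule \cite{Li}. Being nilpotent, $J$ kills the simple objects of $\cM$. Conversely, $\cS_{C/J}$ is semisimple by Maschke's theorem for smash products. So the semisimple objects are those killed by $J$, and this condition is stable under $s\ot-$.
\end{proof}

\subsection{The algebraic group $\bG$}\label{subsec:G}
A tensor equivalence between the comodule categories of two finite-dimensional Hopf algebras $H$ and $\widetilde H$ is given by a bi-Galois object. Equivalently, it is given by a Hopf $2$-cocycle $\sigma$ and an isomorphism $f:H^\sigma\to\widetilde H$ \cite{S1}.

Dually, a tensor autoequivalence of $\Rep D$, where $D=D_V$, is given by a pair $(\phi,J)$. Here $\phi$ is an automorphism of the augmented algebra $D$, the element $J\in D\ot D$ is a normalized twist, and
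\[
\Delta(\phi(d))=J\,(\phi\ot\phi)\Delta(d)\,J^{-1},\qquad d\in D.
\]
The pairs that preserve the braiding form an affine algebraic group $\widetilde\bG$, with product $(\phi,J)(\phi',J')=(\phi\phi',J\,(\phi\ot\phi)(J'))$. The group $\bG$ is its quotient by the closed normal subgroup of pairs $\big(\operatorname{Ad}a,\Delta(a)(a\ot a)^{-1}\big)$, where $a\in D^\times$ and $\varepsilon(a)=1$. Compare \cite{DEN}.

We need two remarks on this structure. First, a braided equivalence $\Rep D_V\simeq\Rep D_{V'}$ is given by a similar pair, so it induces an isomorphism of the algebraic groups. Second, the autoequivalence of $\cZ(\cC_V)$ induced by $(f,\sigma)$ is given by a pair $(\phi,J)$ that is polynomial in $f^{\pm1}$ and $\sigma^{\pm1}$, by the formulas in \cite{MO}. So an algebraic family of pairs $(f,\sigma)$ defines a morphism to $\bG$.

\section{Reflections of Nichols algebras}\label{sec:reflections}

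The material of this section is essentially known \cite{HS,BLS,LP}. We put it in the form that we need.

\subsection{Induction and duality}
Let $R$ be a Hopf algebra in the center of a finite tensor category $\cA$, and let ${}^R\cA$ be the tensor category of left $R$-comodules in $\cA$. When $\cA$ consists of the comodules over a Hopf algebra, ${}^R\cA$ consists of the comodules over the bosonization. For instance $\cC_V={}^\cB\cS$.

Let $\cA_Q$ be a module category, and give $Q$ the trivial $R$-coaction. For a $Q$-bimodule $P$ we have $R\ot P=(R\ot Q)\ot_QP$. Therefore
\begin{equation}\label{eq:base}
{}_Q({}^R\cA)_Q={}^{R\ot Q}({}_Q\cA_Q),
\end{equation}
where $R\ot Q$ is the image of $R$ under the equivalence \ref{M1}.

Next let $R$ be a finite-dimensional Hopf algebra in $\yd K$, seen as an algebra in ${}^R\cS$ through $\Delta$. By the fundamental theorem of Hopf modules, taking coinvariants identifies $R$-bimodules in ${}^R\cS$ with $R$-modules in $\cS$, cf.\ \cite{BD}. We get a tensor equivalence
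\begin{equation}\label{eq:dual}
{}_R({}^R\cS)_R\simeq{}^{R^*}\cS,\qquad P\mapsto{}^{\co R}P.
\end{equation}
It divides dimensions by $\dim R$ and sends $R\ot s\simeq s\ot R$ to $s\in\cS$.

An $\cS$-module category $\cN=\cS_C$ gives two module categories over ${}^R\cS$:
\[
\Ind\cN=({}^R\cS)_C,\qquad\Inf\cN=\cN\text{ with the action through }{}^R\cS\to\cS.
\]
Since ${}_R({}^R\cS)_C\simeq\cS_C$, the Morita equivalence \eqref{eq:dual} takes $\Ind\cN$ to $\Inf\cN$. Exchanging $R$ and $R^*$ and using \eqref{eq:base}, we conclude that
\begin{equation}\label{eq:dualinf}
\text{the dual of ${}^R\cS$ with respect to $\Inf\cN$ is }\ {}^{R^*\ot C}({}_C\cS_C).
\end{equation}

In particular we have two kinds of Morita equivalences.
\begin{itemize}[leftmargin=*]\renewcommand{\labelitemi}{$\circ$}
\item The \emph{duality} $\delta$ from $\cC_{V^*}$ to $\cC_V$, given by \eqref{eq:dual}.
\item For each braided equivalence $F:\yd K\to\yd{K'}$, an \emph{induced equivalence} from $\cC_{F(V)}$ to $\cC_V$, given by \ref{M2} and \eqref{eq:base}.
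\end{itemize}

\subsection{Reflections}
Fix $i\in\I$. The reflection $\rho_iV=\bigoplus_jW_j$ of \cite{AHS} is defined by $W_i=V_i^*$ and $W_j=(\ad V_i)^{m_j}(V_j)$ for $j\ne i$, where $m_j$ is maximal such that this is not zero. The $W_j$ are simple. Their degrees $-\alpha_i$ and $\alpha_j+m_j\alpha_i$ form a basis of $\Z^\theta$.

Put $Q=\cB(V_i)$. This is a left coideal subalgebra of $H$, so $(\cC_V)_Q$ is exact and indecomposable \cite{AM}.

\begin{proposition}\label{prop:reflection}
There is a $\bT$-equivariant tensor equivalence ${}_Q(\cC_V)_Q\simeq\cC_{\rho_iV}$. It divides dimensions by $\dim Q$ and sends $Q\ot s$ to $s$, for $s\in\cS$. Moreover $\dim\cB(\rho_iV)=\dim\cB(V)$.
\end{proposition}

\begin{proof}
Put $H_i=Q\#K$ and $H_i^-=\cB(V_i^*)\#K$. We recall two facts from \cite[\S8]{HS}; see also \cite[\S2]{AA}.
\begin{itemize}[leftmargin=*]\renewcommand{\labelitemi}{$\diamond$}
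\item $H=R\#H_i$, where $R=\cB\big(\bigoplus_{j\ne i}L_j\big)$ and $L_j=\ad Q\,(V_j)$ is a simple object of $\yd{H_i}$.
\item The socle of a simple object of $\yd{H_i}$, as a comodule, is simple in $\yd K$ and determines the object. For $L_j$ it is $V_j$.
\end{itemize}

By \eqref{eq:base} and \eqref{eq:dual}, ${}_Q(\cC_V)_Q$ is the category of comodules over $\Omega(R)\#H_i^-$. Here
\[
\Omega:\yd{H_i}\to\yd{H_i^-},\qquad\Omega(Y)={}^{\co Q}(Y\ot Q),
\]
is a braided equivalence by \ref{M1}. The half-braiding of $Y\ot Q$ with $s\ot Q$ is that of $Y$ with $s$, tensored with $\id_Q$. Hence $\id\ot\varepsilon:\Omega(Y)\to Y$ is an isomorphism in $\yd K$. All these constructions respect the $\Z^\theta$-gradings.

The coaction of $\cB(V_i^*)$ raises the $\alpha_i$-degree. So the socle of the simple object $\Omega(L_j)$ is its top component $W_j$. The two facts above, applied to $\rho_iV$, now give
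\[
\Omega(R)\#H_i^-=\cB\Big(\bigoplus_{j\ne i}\Omega(L_j)\Big)\#H_i^-\simeq\cB(\rho_iV)\#K.
\]
The remaining claims follow from the construction.
\end{proof}

We call the resulting Morita equivalence from $\cC_V$ to $\cC_{\rho_iV}$ a \emph{reflection of index $\dim Q$}. It takes a module category $\cM$ to the category ${}_Q\cM$ of left $Q$-modules in $\cM$. The index of a composite of reflections is the product of the indices.

A \emph{standard equivalence} from $\cC_V$ to $\cC_W$ is a composite of reflections and inverses of dualities. It is $\bT$-equivariant, and the degrees of the simple summands of $W$ form a basis of $\Z^\theta$. In particular, the usual grading of $\cB(W)$ comes from a cocharacter of $\bT$.

\section{Lusztig algebras}\label{sec:lusztig}

\subsection{Based equivalences}
Let $R$ be a finite-dimensional Hopf algebra in $\yd K$. A tensor equivalence $\cC_V\to{}^R\cS$ is \emph{based} if its restriction to $\cS$ is identified with the identity. This means that the socle of its bi-Galois object $E$ is identified with $K$.

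Choose an isomorphism of right comodules $H\simeq E$ extending $\id_K$. The corresponding pair $(f,\sigma)$ has $\sigma$ trivial on $K\ot K$ and $f|_K=\id$. Hence $\gr H^\sigma=H$ for the coradical filtration, and $\gr f$ restricts to an isomorphism
\begin{equation}\label{eq:gr}
\cB(V)\simeq\gr R.
\end{equation}

Taking $R=\cB$, we get a homomorphism from the group of classes of based autoequivalences of $\cC_V$ to $\Aut V$, which is clearly split. Let $\bN_V$ be its kernel. By \ref{M3},
\begin{equation}\label{eq:index}
\text{the image of $\bN_V\rtimes\Aut V$ has finite index in $\Aut^\ot(\cC_V)$.}
\end{equation}
Let $E_u$ be the bi-Galois object of $u\in\bN_V$. Thus $\gr E_u=H$ as a bicomodule algebra.

\begin{lemma}\label{lem:pu}
Let $u,u'\in\bN_V$.
\begin{enumerate}[label=\rm(\alph*)]
\item There is a unique map of $H$-bicomodule algebras $p_u:T(V)\#K\to E_u$ extending $\id_K$. It is surjective, and $p_{uu'}=(p_u\ot p_{u'})\Delta$.
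\item If $u$ fixes the class of the module category $\Inf\cS$, then $u=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Composing both coactions with $\pi$ makes $(E_u)_1$ a Hopf bimodule over $K$. It is an extension of $V\#K$ by $K$. By semisimplicity and \eqref{eq:notrivial}, this extension has a unique splitting $j$. The degree one parts of the two coactions on $j(v)$, for $v\in V$, are read in $\gr E_u=H$. So these coactions are
\[
j(v)\mapsto v\ot1+v_{(-1)}\ot j(v_{(0)}),\qquad j(v)\mapsto j(v)\ot1+v_{(-1)}\ot v_{(0)}.
\]
Hence $j$ extends to a map $p_u$ as required, and $p_u$ is onto because $\gr p_u$ is. Any such map restricts to a splitting, which proves uniqueness. The last formula follows from uniqueness, since $E_{uu'}=E_u\square_HE_{u'}$.

(b) We have an equivalence between the module categories $\cS$ defined by $\pi u$ and by $\pi$. As an $\cS$-module functor it is $-\ot s$, with $s$ invertible. Composing with $-\ot s^*$, we may assume that it is the identity. Its $\cC_V$-module structure is then a tensor isomorphism $\pi u\simeq\pi$ that is the identity on $\cS$.

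In other words, we have an isomorphism $E_u\to H$ of $(K,H)$-bicomodule algebras extending $\id_K$. By uniqueness of the splitting it maps $j(V)$ to $V$, and by right colinearity it maps $j(v)$ to $v$. So it is also left $H$-colinear, and $u=1$.
\end{proof}

\subsection{The universal central extension}
We call a pre-Nichols algebra $R$ of $V$ \emph{central} if $Z=R^{\co\cB}$ is a trivial Yetter-Drinfeld module. The name is justified by \eqref{eq:notrivial}, as follows.

The adjoint action $V\ot Z\to Z$ vanishes, so $Z$ is central in $R\#K$. The component $Z\to V\ot Z$ of the left $\cB$-coaction vanishes too. As $\cB$ is coradically graded, that coaction is trivial. The left and right coinvariants have the same Hilbert series, so they coincide, and $Z$ is a Hopf subalgebra.

By \cite[\S3]{A+}, $R$ is free over $Z$ and cofree over $\cB$, and $\cB=R/Z^+R$. Thus $R\#K$ is a cleft $H$-extension of $Z$ on both sides. Let
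\[
\Rel V=\cJ/(V\cJ+\cJ V)
\]
be the finite-dimensional module of minimal relations. There is a surjection
\begin{equation}\label{eq:rel}
\Rel V\twoheadrightarrow Z^+R/Z^+R^+\simeq Z^+/(Z^+)^2.
\end{equation}
So $Z$ is a finitely generated commutative connected graded Hopf algebra, that is, the algebra of functions on a unipotent group.

\begin{proposition}\label{prop:central}
There is a central pre-Nichols algebra $\dpn(V)$ of which all the others are quotients. The group of characters of $Z_V=\dpn(V)^{\co\cB}$ is $\bN_V$. For the resulting structure of unipotent group, $\bN_V\rtimes\Aut V\to\bG$ is a morphism of algebraic groups.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:pu}(a), $\bigcap_u\ker p_u$ is a bi-ideal of $T(V)\#K$. It is a Hopf subbimodule over $K$, so it has the form $\cI\#K$. Taking $u=1$ shows that $\cI\subset\cJ$. The scalars in $\Aut V$ permute the $\ker p_u$, so $\cI$ is graded. Put $\dpn(V)=T(V)/\cI$.

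If $z\in Z_V$, then $p_u(z)$ is right coinvariant in $E_u$, hence a scalar. The $p_u$ are jointly injective on $\dpn(V)$, and they commute with the action and coaction of $K$. So $Z_V$ is trivial.

Now let $R$ be any central pre-Nichols algebra, with coinvariants $Z$. The fibre of $R\#K$ at a character of $Z$ is a bi-Galois object $E_u$ with $u\in\bN_V$. By uniqueness, the projection to this fibre is induced by $p_u$. These projections are jointly injective, because $R$ is free over the reduced affine algebra $Z$. So $R$ is a quotient of $\dpn(V)$.

For $R=\dpn(V)$, this construction is inverse to $u\mapsto p_u|_{Z_V}$, by comparing dimensions. The latter map is a homomorphism by Lemma \ref{lem:pu}(a). Finally, a cleaving map $H\to\dpn(V)\#K$ provides pairs $(f_u,\sigma_u)$ that depend algebraically on $u$. The last claim follows from \S\ref{subsec:G}.
\end{proof}

The algebra $Z_V$ is connected graded. Hence there is a cocharacter $\gamma$ of $\bT$ such that
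\begin{equation}\label{eq:contract}
\lim_{t\to0}\gamma(t)\,u\,\gamma(t)^{-1}=1\qquad\text{for all }u\in\bN_V.
\end{equation}

\begin{definition}
The \emph{Lusztig algebra} $\cL(V)$ is the graded dual of $\dpn(V^*)$.
\end{definition}

Dualizing $Z_{V^*}\hookrightarrow\dpn(V^*)\twoheadrightarrow\cB(V^*)$ gives the extension announced in the Introduction. By \eqref{eq:rel}, $\n_V$ embeds in $\Hom(\Rel V,\ku)$. The next result is needed only for the examples.

\begin{proposition}\label{prop:lie}
If $\Hom(\Rel V,V)=0$ in $\yd K$, then $\n_V=\Hom(\Rel V,\ku)$.
\end{proposition}

\begin{proof}
We work in the graded dual of $T(V)$, which contains $\cJ^\perp=\cB(V^*)$. Let $\mathcal Y$ be the space of its elements that are morphisms $T(V)\to\ku$ in $\yd K$ and vanish on $\ku+V\cJ+\cJ V$. By semisimplicity, $\mathcal Y$ maps onto $\Hom(\Rel V,\ku)$.

For $y\in\mathcal Y$ we have $\Delta(y)=y\ot1+1\ot y+\omega$, with $\omega\in\cJ^\perp\ot\cJ^\perp$. Let $\xi\in V^*$. As $y$ braids trivially with everything,
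\[
\Delta([y,\xi])=[y,\xi]\ot1+1\ot[y,\xi]+[\omega,\Delta(\xi)].
\]
Hence $[y,\xi]$ vanishes on $V\cJ+\cJ V$. Thus $\xi\mapsto[y,\xi]|_\cJ$ is a morphism $V^*\to(\Rel V)^*$, which is zero by hypothesis. It follows that $[y,\cJ^\perp]\subset\cJ^\perp$.

So $\cJ^\perp$ and $\mathcal Y$ generate a post-Nichols algebra that is spanned, as a left or right $\cJ^\perp$-module, by products of elements of $\mathcal Y$. Its graded dual is therefore a central pre-Nichols algebra. By Proposition \ref{prop:central}, each $y\in\mathcal Y$ factors through $\dpn(V)$. Then $y|_\cJ$ factors through \eqref{eq:rel}, that is, it lies in $\n_V$.
\end{proof}

\section{Morita equivalences}\label{sec:morita}

\subsection{The first two layers}
Let $\cM$ be a module category over $\cC=\cC_V$. Let $X\in\cM$ be simple, put $A=\iEnd(X)$, and identify $\cM$ with $\cC_A$. By Lemma \ref{lem:ss}, the semisimple objects form an $\cS$-module category $\cM_0$.

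A simple object $P$ is a quotient of $P_0\ot A$, which is semisimple. So $\cM_0$ consists of the direct summands of the objects $s\ot A$, $s\in\cS$. The internal End of $X$ in $\cS$ is $A_0$, whence $\cM_0\simeq\cS_{A_0}$ via $P\mapsto P_0$. Moreover,
\begin{equation}\label{eq:right}
P\simeq P_0\ot_{A_0}A\quad\text{and}\quad P_1=P_0A_1\qquad\text{for }P\in\cM_0,
\end{equation}
since this holds for $s\ot A$ and passes to summands.

The category ${}_{A_0}\cS$ is also semisimple, and $\Hom(\ku,A_0)=\ku$. So $A_0$ is simple in ${}_{A_0}\cS$. A non-zero left ideal of $A$ in $\cC$ meets $A_0$, hence contains $1$. Thus $A$ is simple in ${}_A\cC$, and the same argument gives
\begin{equation}\label{eq:left}
P_1=A_1P_0\qquad\text{for every semisimple }P\in{}_A\cC.
\end{equation}

The following proposition is the key point. For a general module category, $\kappa(A_1)$ is only an $A_0$-subbimodule of $V\ot A_0$.

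\begin{proposition}\label{prop:layers}
Assume that $\cM$ is a Morita equivalence from $\cC_{V'}$ to $\cC_V$. Then:
\begin{enumerate}[label=\rm(\alph*)]
\item $\cM_0$ is a Morita equivalence from $\cS'$ to $\cS$.
\item $\kappa(A_1)=Y\ot A_0$ for some subobject $Y\subset V$ in $\yd K$.
\end{enumerate}
\end{proposition}

\begin{proof}
Identify $\cC_{V'}$ with ${}_A\cC_A$, so that $\cS'$ consists of the semisimple bimodules. Let $P\in\cS'$. Apply Lemma \ref{lem:ss} to the actions of $\cS'$ on $\cC_A$ and on ${}_A\cC$. It shows that $P=A\ot_AP=P\ot_AA$ is semisimple both as a right and as a left module.

(a) By \eqref{eq:right}, $(P'\ot_AP)_0=P'_0\ot_{A_0}P_0$ for $P'\in\cM_0$ and $P\in\cS'$. Hence
\[
\Phi:\cS'\to{}_{A_0}\cS_{A_0},\qquad P\mapsto P_0,
\]
is a tensor functor, and it describes the action of $\cS'$ on $\cM_0$.

Every simple $A_0$-bimodule $p$ embeds in some $A_0\ot s\ot A_0\subset(A\ot s\ot A)_0$. The functor $P\mapsto P_0$ is left exact on ${}_A\cC_A$. So $p$ occurs in $P_0$ for some composition factor $P$ of the bimodule $A\ot s\ot A$. Thus $\Phi$ is surjective, and $\dim K'\ge\dim K$ by \ref{M1} and \ref{M4}. The inverse Morita equivalence gives the opposite inequality. By \ref{M4}, $\Phi$ is an equivalence.

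(b) Regard $V\ot A_0$ as an object of $\cZ({}_{A_0}\cS_{A_0})$. By \eqref{eq:kappa}, $\kappa(A_1)$ is a subbimodule. By (a), any $A_0$-bimodule in $\cS$ is of the form $P_0$, with $P\in\cS'$. By \eqref{eq:kappa}, the half-braiding
\[
P_0\ot_{A_0}(V\ot A_0)\longrightarrow(V\ot A_0)\ot_{A_0}P_0=V\ot P_0
\]
maps $P_0\ot_{A_0}\kappa(A_1)$ onto $\kappa(P_0A_1)$. Now \eqref{eq:right}, \eqref{eq:left} and \eqref{eq:kappa} give
\[
\kappa(P_0A_1)=\kappa(P_1)=\kappa(A_1P_0)=\kappa(A_1)\ot_{A_0}P_0.
\]
So $\kappa(A_1)$ is a subobject of $V\ot A_0$ in the center. We conclude by \ref{M1}.
\end{proof}

\subsection{Moving into general position}
For any non-zero object $X$ of a module category over $\cC_V$, put
\[
r(X)=\dim A/\dim A_0,\qquad A=\iEnd(X).
\]
By \eqref{eq:hull}, $1\le r(X)\le\dim\cB$.

\begin{lemma}\label{lem:r}
Let $X\ne0$ be an object of a module category $\cM$ over $\cC_V$.
\begin{enumerate}[label=\rm(\alph*)]
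\item If $\cM$ is semisimple, then $r(X)=\dim\cB$. The converse holds when $X$ is simple.
\item Let $Q=\cB(V_i)$, and regard $Q\ot X$ as an object of the $\cC_{\rho_iV}$-module category ${}_Q\cM$. Then $r(Q\ot X)\le\dim Q\cdot r(X)$. Equality holds if $(Q\ot A)_0=1\ot A_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{eq:hull}, $r(X)=\dim\cB$ if and only if the functor $\Hom(-,A)=\Hom(-\ot X,X)$ is exact. This holds when $\cM$ is semisimple.

Conversely, assume that the functor is exact, and apply it to an embedding of $\ku$ in a projective object $P$. We see that $X$ is a summand of $P\ot X$, so $X$ is projective. If $X$ is simple, every simple object is a summand of some $s\ot X$, and is therefore projective.

(b) For a $Q$-bimodule $P$ in $\cC$ we have
\begin{align*}
\Hom_{{}_Q\cM}\big(P\ot_Q(Q\ot X),\,Q\ot X\big)&=\Hom_{{}_Q\cC}(P,Q\ot A)\\
&=\Hom_{{}_Q\cC_Q}(P,Q\ot A\ot Q^*).
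\end{align*}
By Proposition \ref{prop:reflection}, the internal End of $Q\ot X$ in $\cC_{\rho_iV}$ has dimension $\dim Q\cdot\dim A$. Taking $P=Q\ot s$ shows that its socle is isomorphic to $(Q\ot A)_0$, which contains $1\ot A_0$.
\end{proof}

\begin{lemma}\label{lem:step}
Let $\cM$ be a Morita equivalence from $\cC_{V'}$ to $\cC_V$, and let $X\in\cM$ be simple. Suppose that $\cM$ is not semisimple. Then there is $i\in\I$ such that, for $Q=\cB(V_i)$, the object $Q\ot X$ of ${}_Q\cM$ is simple and $r(Q\ot X)=\dim Q\cdot r(X)$.
\end{lemma}

\begin{proof}
Let $Y$ be as in Proposition \ref{prop:layers}. If $Y=V$, then $\gr A=\cB\,\underline\ot\,A_0$, because $V$ generates $\cB$. This is excluded by Lemma \ref{lem:r}(a). So some $V_i$ is not contained in $Y$, and then $V_i\cap Y=0$.

Let $C\supset A_0$ be the largest subobject of $A$ that lies in the tensor subcategory $\cC_{V_i}$. Then
\[
\kappa(C_1)\subset(V_i\ot A_0)\cap(Y\ot A_0)=0,
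\]
so $C=A_0$. A morphism $s\to Q\ot A$, with $s\in\cS$, corresponds by duality to a morphism from an object of $\cC_{V_i}$ to $A$. Hence it lands in $Q\ot A_0$. Therefore
\[
(Q\ot A)_0=(Q\ot A_0)_0=1\ot A_0,
\]
and Lemma \ref{lem:r}(b) gives the value of $r(Q\ot X)$.

Finally, a non-zero $(Q,A)$-subbimodule of $Q\ot A$ meets the socle $1\ot A_0$. It contains $1\ot A$, since $A$ is a simple right module. So it is all of $Q\ot A$.
\end{proof}

The last step of the next proof is close to the characterization of Nichols algebras in \cite{Me}.

\begin{proposition}\label{prop:open}
Let $\cM$ be a semisimple Morita equivalence from $\cC_{V'}$ to $\cC_V$. Let $F:\yd K\to\yd{K'}$ be the braided equivalence given by $\cN=\cM_0$. Then $F(V^*)\simeq V'$. Moreover $\cM\simeq u\cdot\Inf\cN$ as $\cC_V$-module categories, for some $u\in\bN_V$.
\end{proposition}

\begin{proof}
The category $\cC_V$ acts on $\cM=\cN$ by right $\cS'$-module functors. By Proposition \ref{prop:layers}(a), these functors form the category $\cS$. So the action factors through a tensor functor $\pi_\cM:\cC_V\to\cS$ that is the identity on $\cS$.

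By Tannakian reconstruction we obtain a Hopf algebra with a projection onto $K$, that is, a bosonization $R\#K$. We also obtain a based equivalence $\cC_V\simeq{}^R\cS$ under which $\cM$ becomes $\Inf\cN$. By \eqref{eq:dualinf}, there is then a based equivalence $\cC_{V'}\simeq{}^{F(R^*)}\cS'$.

Apply \eqref{eq:gr} to both equivalences. We see that $R$ is generated by its space of primitive elements $\mathcal P(R)\simeq V$, and that $R^*$ is generated by $\mathcal P(R^*)\simeq F^{-1}(V')$. A primitive element of $R^*$ that vanishes on the generators $\mathcal P(R)$ is zero, and symmetrically. So $\mathcal P(R^*)\simeq V^*$, which proves the first claim.

The pairing of $R^*$ with $R$ now pulls back to the unique Hopf pairing of $T(V^*)$ with $T(V)$ that extends the evaluation. The radical of the latter in $T(V)$ is $\cJ$. Hence $R\simeq\cB(V)$. So $\cM$ is the image of $\Inf\cN$ under a based autoequivalence of $\cC_V$. Since $\Aut V$ fixes $\Inf\cN$, this autoequivalence may be taken in $\bN_V$.
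\end{proof}

\begin{theorem}\label{thm:factor}
Let $\cM$ be a Morita equivalence from $\cC_{V'}$ to $\cC_V$, and let $X\in\cM$ be simple. Then there exist
\begin{itemize}[leftmargin=*]\renewcommand{\labelitemi}{$\circ$}
\item a composite of reflections $\cR$ from $\cC_V$ to some $\cC_W$, of index $\dim\cB/r(X)$,
\item an element $u\in\bN_W$,
\item a Morita equivalence $\cN$ from $\cS'$ to $\cS$, whose braided equivalence takes $W^*$ to $V'$,
\end{itemize}
such that $\cR\cM\simeq u\cdot\Inf\cN$ as $\cC_W$-module categories. Consequently $\cM$ is the composite of a tensor autoequivalence of $\cC_{V'}$, an induced equivalence, a duality, the autoequivalence $u$, and $\cR^{-1}$.
\end{theorem}

\begin{proof}
Apply Lemma \ref{lem:step} repeatedly. Each step multiplies $r$ by the index of the reflection, which is at least $2$. The upper bound $\dim\cB$ does not change. So we reach a semisimple category, where $r=\dim\cB$, and Proposition \ref{prop:open} applies.

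For the last claim, recall that $\Inf\cN=\delta(\Ind\cN)$. Two Morita equivalences with the same underlying left module category differ by a tensor equivalence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iso}]
Conditions (i) and (ii) are equivalent by \ref{M1} and \ref{M2}. Section \ref{sec:reflections} shows that (iii) implies (ii).

Assume (ii). Theorem \ref{thm:factor} gives an iterated reflection $W_1$ of $V$ and a braided equivalence $F_1$ with $F_1(W_1^*)\simeq V'$. Apply the same theorem to the identity of $\cC_{W_1}$. We get an iterated reflection $W$ of $W_1$ and a braided autoequivalence $F_2$ of $\yd K$ with $F_2(W^*)\simeq W_1$. Then $F_1F_2(W)\simeq V'$.
\end{proof}

\subsection{Reductivity}
The group $\bG=\BrPic(\cC_V)$ acts on the set of classes of module categories over $\cC_V$. Let $\bP$ and $\bP^-$ be the stabilizers of $\Ind\cS=\cC_V$ and of $\Inf\cS$. Let $\bL\subset\bP\cap\bP^-$ be the image of $\Aut V$.

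The kernel of $\Aut V\to\bL$ is finite. Indeed, a tensor autoequivalence that is trivial in $\bG$ is isomorphic to the conjugation by one of the finitely many invertible objects. And a Hopf algebra automorphism that induces the identity of $\cC_V$, up to isomorphism, is the conjugation by one of the finitely many characters of $H$.

By Lemma \ref{lem:pu}(b), $\bN_V$ embeds in $\bG$ and meets $\bP^-$ trivially. The group $\bP$ is the image of $\Aut^\ot(\cC_V)$. By \eqref{eq:index} and Proposition \ref{prop:central}, it is closed, and
\begin{equation}\label{eq:P}
\bP^\circ=\bN_V\rtimes\bL,\qquad\bP^\circ\cap\bP^-=\bL.
\end{equation}

\begin{proposition}\label{prop:parabolic}
The group $\bP$ contains a Borel subgroup of $\bG^\circ$.
\end{proposition}

\begin{proof}
We identify the variety $\bG/\bP$ with the orbit of $\Ind\cS$. Each of its points underlies a Morita equivalence from $\cC_V$ to itself. A standard equivalence from $\cC_V$ to $\cC_W$ identifies $\bG$ with $\BrPic(\cC_W)$ as algebraic groups, compatibly with $\bT$. In this way $\bN_W$ becomes a subgroup of $\bG$.

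\smallskip\noindent\emph{Step 1: limits.}
Let $x\in\bG/\bP$ and let $\Sigma$ be a standard equivalence with source $\cC_V$. Applying Theorem \ref{thm:factor} to $\Sigma x$, we get $\cR$, $W$, $u$ and $\cN$ such that
\begin{equation}\label{eq:limit}
x=u\cdot x_0,\qquad x_0=(\cR\Sigma)^{-1}\Inf\cN,\qquad u\in\bN_W.
\end{equation}
Then $x_0$ lies in $\bG/\bP$ and is fixed by $\bT$. By \eqref{eq:contract} for $W$, we have $x_0=\lim_{t\to0}\gamma(t)x$ for some cocharacter $\gamma$ of $\bT$.

\smallskip\noindent\emph{Step 2: $\bT$ has finitely many fixed points in $\bG/\bP$.}
Take $\Sigma=\id$. If $x$ is fixed, then $x=x_0$. There are finitely many possibilities for $\cR$, since its index is at most $\dim\cB$. There are finitely many for $\cN$, by \ref{M3}.

\smallskip\noindent\emph{Step 3: a closed orbit.}
Let $\bB$ be a Borel subgroup of $\bG^\circ$ containing the image of $\bT$, and let $O$ be a closed $\bB$-orbit in $\bG/\bP$. By Step 1, $O$ contains a $\bT$-fixed point $x_1$. We claim that it is the only one.

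Suppose that $bx_1$ is also fixed, with $b\in\bB$. Then $\bT$ and $b^{-1}\bT b$ lie in the stabilizer $\bB_{x_1}$. After multiplying $b$ on the right by an element of $\bB_{x_1}$, they lie in a common torus. That torus embeds in the abelian group $\bB/R_u(\bB)$, so $b$ centralizes $\bT$. Thus the fixed points in $O$ form one orbit of the centralizer of $\bT$ in $\bB$. This centralizer is connected, and the claim follows from Step 2.

Consequently, $x_0=x_1$ in \eqref{eq:limit} for every $x\in O$ and \emph{every} choice of $\Sigma$.

\smallskip\noindent\emph{Step 4: $O$ is a point.}
By Step 2, $x_1=\cR_1^{-1}\Inf\cN_1$ for some $\cR_1$ and $\cN_1$. Choose $\Sigma=\delta^{-1}\cR_1$. Then $\Sigma x_1=\Ind\cN_1$, and this category has an object with $r=1$.

Let $x\in O$, let $X$ be a simple object of $\Sigma x$, and let $\cR$ be as in \eqref{eq:limit}. Its index is $d=\dim\cB/r(X)$. Since $x_0=x_1$, the category $\cR(\Ind\cN_1)=\Inf\cN$ is semisimple. Both parts of Lemma \ref{lem:r}, applied along $\cR$ to the object with $r=1$, give $\dim\cB\le d$.

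Hence $r(X)=1$, that is, $\iEnd(X)$ lies in $\cS$. So $\Sigma x$ is induced from an $\cS$-module category, and $x$ is fixed by $\bT$. By Step 3, $x=x_1$.

Thus $\bB$ fixes a point of $\bG/\bP$, and a conjugate of $\bB$ is contained in $\bP$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reductive}]
The duality $\delta$ identifies $\bP^-$ with the group $\bP$ of the datum $(K,V^*)$. So $\bP^\circ$ and $(\bP^-)^\circ$ are both parabolic in $\bG^\circ$, by Proposition \ref{prop:parabolic}.

The unipotent radical of $\bG^\circ$ lies in every Borel subgroup. By \eqref{eq:P}, it is a normal unipotent subgroup of the reductive group $\bL$. So it is trivial.

By \eqref{eq:P} for $V^*$, the unipotent radical of $(\bP^-)^\circ$ is $\bN_{V^*}$, and its Levi subgroups have dimension $\dim\Aut V^*=\dim\bL$. Hence $\bL=\bP^\circ\cap(\bP^-)^\circ$ is a Levi subgroup of both parabolic subgroups. This means that they are opposite. The decomposition of $\g$ follows, and the image of $\bT$ is a maximal torus of $\bG^\circ$.
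\end{proof}

\section{Quantum divided power algebras}\label{sec:dpa}

\subsection{Definition}
Put $D=D_V$. The Lie algebra $\widetilde\g$ of $\widetilde\bG$ consists of twisted derivations in the sense of Davydov \cite{Da}, and the construction below follows his. An element of $\widetilde\g$ is a pair $\xi=(\partial,j)$, compatible with the braiding. Here $\partial$ is a derivation of $D$ with values in $D^+$, the element $j\in D^+\ot D^+$ is a $2$-cocycle of the cobar complex, and
\[
\Delta(\partial d)=\partial^{(2)}\Delta(d)+[j,\Delta(d)],\qquad\partial^{(2)}=\partial\ot\id+\id\ot\partial.
\]
The bracket is
\[
[\xi,\xi']=\big([\partial,\partial'],\ \partial^{(2)}j'-\partial'^{(2)}j+[j,j']\big).
\]

We have $\g=\widetilde\g/\iota(D^+)$, where $\iota(d)=(\ad d,\ \Delta(d)-d\ot1-1\ot d)$ and $\ad d=[d,-]$. The map $\iota$ is injective, because $D$ has no non-zero primitive elements. Also $[\xi,\iota(d)]=\iota(\partial d)$.

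\begin{definition}
The \emph{quantum divided power algebra} $\cU(V)$ is the quotient of $D\rtimes U(\widetilde\g)$ by the relations $\iota(d)=d$, for $d\in D^+$. Its coproduct extends that of $D$ by
\[
\Delta(\xi)=\xi\ot1+1\ot\xi+j,\qquad\xi=(\partial,j)\in\widetilde\g.
\]
\end{definition}

The formulas above say exactly that $\Delta$ is well defined and coassociative. This algebra differs from the double $\cU_\bq$ of \cite{AAR1}. Like Lusztig's, it has divided powers in the Cartan part too, namely the summand $\End V$ of $\g$.

\subsection{Basic properties}

\begin{proof}[Proof of Theorem \ref{thm:frobenius}]
In $D\rtimes U(\widetilde\g)$, the elements $\iota(d)-d$ commute with $D$ and span a $\widetilde\g$-stable subspace. Use them as PBW generators in place of the $\iota(d)$. We find that $\cU(V)$ has a filtration, starting with $D$, whose associated graded algebra is $D\ot S(\g)$. So $\cU(V)$ is noetherian, of Gelfand-Kirillov dimension $\dim\g$. The filtration is also a coalgebra filtration. Hence the coradical lies in $D$, and $\cU(V)$ has an antipode.

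Since $D^+$ is $\widetilde\g$-stable, $D^+\cU(V)=\cU(V)D^+$. The quotient by this Hopf ideal is $U(\g)$. This proves (a).

Let $M$ be a simple $D$-module. The connected group $\widetilde\bG^\circ$ preserves its annihilator, so $\widetilde\g$ acts on $\End_\ku M$ by derivations, which are inner. Consider the Lie algebra of pairs $(\xi,a)\in\widetilde\g\times\End_\ku M$ such that $[a,d]=\partial d$ on $M$ for all $d\in D$. Its quotient by the pairs $(\iota(d),d)$ is a central extension of $\g$ by $\ku$. A splitting of it is the same as an extension of $M$ to $\cU(V)$.

As $\g$ is reductive, it suffices to find a splitting over the center of $\g$, which lies in $\Lie\bT$. A simple module over the finite-dimensional $\Z^\theta$-graded algebra $D$ admits a compatible grading. Such a grading gives a splitting over $\Lie\bT$. So $\widetilde M$ exists.

For any $\cU(V)$-module $M'$, the space $E=\Hom_D(\widetilde M,M')$ is a $\g$-module, by $\xi\cdot e=\xi e-e\xi$. The evaluation $\widetilde M\ot\Fr^*E\to M'$ is injective by Schur's lemma. It is $\cU(V)$-linear, because $j\in D^+\ot D^+$ acts by zero on the source. If $M'$ is simple, then $E\ne0$ for some $M$, and so $M'\simeq\widetilde M\ot\Fr^*E$.

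Finally, the submodules of $\widetilde M\ot\Fr^*E$ are the $\widetilde M\ot\Fr^*E'$, with $E'$ a $\g$-submodule of $E$. We recover $M$ by restriction to $D$, and $E$ by applying $\Hom_D(\widetilde M,-)$. This proves (b).
\end{proof}

\subsection{Abelian groups}
Let $K=\ku\Gamma$, with $\Gamma$ finite abelian. Then $V$ is given by a family of weights $a_i=(g_i,\chi_i)\in\Gamma\times\widehat\Gamma$. For $\mu\in\Z^\theta$ put $a_\mu=\prod_ia_i^{\mu_i}$. The reflection $\rho_i$ replaces $a_j$ by $a_ja_i^{-c_{ij}}$, where $(c_{ij})$ is the Cartan matrix of $\bq=(\chi_j(g_i))$.

Every finite-dimensional pointed Hopf algebra with group $\Gamma$ is a cocycle deformation of $\cB(V)\#\ku\Gamma$, where $V$ is its infinitesimal braiding \cite{An1,AGI}. So its comodule category is $\cC_V$. The braided equivalences $\yd{\ku\Gamma}\to\yd{\ku\Gamma'}$ correspond to the isometries for the quadratic forms $(g,\chi)\mapsto\chi(g)$ \cite[\S8.4]{EGNO}. Theorem \ref{thm:iso} thus reads as follows.

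\begin{corollary}\label{cor:pointed}
Consider two finite-dimensional pointed Hopf algebras with abelian groups $\Gamma$, $\Gamma'$ and weights $(a_i)$, $(a'_i)$. Their comodule categories are Morita equivalent if and only if some isometry $\Gamma\times\widehat\Gamma\to\Gamma'\times\widehat{\Gamma'}$ takes an iterated reflection of $(a_i)$ to a permutation of $(a'_i)$. \qed
\end{corollary}

By \cite[\S6]{AKM}, no minimal relation of $\cB_\bq$ has the weight of a generator. So Proposition \ref{prop:lie} applies, and Theorem \ref{thm:reductive} gives the root system.

\begin{corollary}\label{cor:roots}
The roots of $\g$ are the $\alpha_i-\alpha_j$ with $i\ne j$ and $a_i=a_j$, together with the $\pm\mu$, where $\mu$ is the degree of a minimal relation of $\cB_\bq$ and $a_\mu=1$. \qed
\end{corollary}

\begin{remark}
Suppose that $a_{N_\beta\beta}=1$ for each Cartan root $\beta$, where $N_\beta$ is the order of $q_{\beta\beta}$. The coinvariants of $\dpn_\bq$ are generated by the powers $x_\beta^{N_\beta}$ \cite{An2}. So $\dpn_\bq$ is central, and likewise for $V^*$. Hence $\cL_\bq\subset\cL(V)$. By \eqref{eq:rel}, equality holds if no other defining relation has trivial weight. If moreover the $a_i$ are distinct, then $\bL$ is a torus, and we recover the result of \cite{AAR2} quoted in the Introduction.
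\end{remark}

\begin{example}
For the small quantum Borel algebra of $\mathfrak a$ at a root of unity of large odd order $\ell$, the roots of $\g$ are $\ell$ times those of $\mathfrak a$, as in \cite{DEN}. For an exterior algebra over $\Z/2$, the relations have degrees $\alpha_i+\alpha_j$ with $i\le j$, and $\g=\mathfrak{sp}_{2\theta}$, as in \cite{BN}.

Now let $\Gamma=\langle g\rangle\simeq\Z/3$ and $a_1=a_2=(g,\chi)$, with $\chi(g)\ne1$. The braiding is of Cartan type $A_2$. The minimal relations have degrees
\[
3\alpha_1,\quad2\alpha_1+\alpha_2,\quad\alpha_1+2\alpha_2,\quad3\alpha_2,\quad3\alpha_1+3\alpha_2,
\]
and all have trivial weight. Together with $\alpha_1-\alpha_2$, they form the positive roots of $G_2$. So $\g$ is of type $G_2$, and $\cL(V)$ is strictly larger than $\cL_\bq$.
\end{example}

\subsection{Simple Yetter-Drinfeld modules}
When $V$ is simple, $\g$ is reductive of rank one.

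\begin{corollary}
If $V$ is simple, then either $\g=\ku$ and $\cL(V)=\cB(V)$, or $\g=\mathfrak{sl}_2$ and $\cL(V)$ is an extension of $\ku[y]$ by $\cB(V)$. \qed
\end{corollary}

\begin{example}
Let $n\in\{3,4,5\}$, and let $V$ be the Yetter-Drinfeld module over $\mathbb S_n$ with basis $x_{ij}=-x_{ji}$, indexed by the transpositions. Then $\cB(V)$ is the quadratic Fomin-Kirillov algebra \cite{MS,GHV}. The module $\Rel V$ is supported on even permutations, so $\Hom(\Rel V,V)=0$. Its component at the identity is the permutation module spanned by the $x_{ij}^2$, so $\dim\Hom(\Rel V,\ku)=1$.

By Proposition \ref{prop:lie}, $\g=\mathfrak{sl}_2$. Thus the double of each of these three algebras has a quantum Frobenius map $\cU(V)\to U(\mathfrak{sl}_2)$, with a divided power dual to $\sum_{i<j}x_{ij}^2$.
\end{example}

\begin{thebibliography}{AAR2}

\bibitem[AA]{AA} N. Andruskiewitsch, I. Angiono, \emph{On Nichols algebras over basic Hopf algebras}, Math. Z. 296 (2020).

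\bibitem[A+]{A+} N. Andruskiewitsch, I. Angiono, A. Garc\'ia Iglesias, A. Masuoka, C. Vay, \emph{Lifting via cocycle deformation}, J. Pure Appl. Algebra 218 (2014).

\bibitem[AAR1]{AAR1} N. Andruskiewitsch, I. Angiono, F. Rossi Bertone, \emph{The quantum divided power algebra of a finite-dimensional Nichols algebra of diagonal type}, Math. Res. Lett. 24 (2017).

\bibitem[AAR2]{AAR2} N. Andruskiewitsch, I. Angiono, F. Rossi Bertone, \emph{Lie algebras arising from Nichols algebras of diagonal type}, Int. Math. Res. Not. (2023).

\bibitem[AAY]{AAY} N. Andruskiewitsch, I. Angiono, M. Yakimov, \emph{Poisson orders on large quantum groups}, Adv. Math. 428 (2023).

\bibitem[AHS]{AHS} N. Andruskiewitsch, I. Heckenberger, H.-J. Schneider, \emph{The Nichols algebra of a semisimple Yetter-Drinfeld module}, Amer. J. Math. 132 (2010).

\bibitem[AM]{AM} N. Andruskiewitsch, M. Mombelli, \emph{On module categories over finite-dimensional Hopf algebras}, J. Algebra 314 (2007).

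\bibitem[An1]{An1} I. Angiono, \emph{On Nichols algebras of diagonal type}, J. Reine Angew. Math. 683 (2013).

\bibitem[An2]{An2} I. Angiono, \emph{Distinguished pre-Nichols algebras}, Transform. Groups 21 (2016).

\bibitem[AGI]{AGI} I. Angiono, A. Garc\'ia Iglesias, \emph{Liftings of Nichols algebras of diagonal type II. All liftings are cocycle deformations}, Selecta Math. 25 (2019).

\bibitem[AKM]{AKM} I. Angiono, M. Kochetov, M. Mastnak, \emph{On rigidity of Nichols algebras}, J. Pure Appl. Algebra 219 (2015).

\bibitem[AV]{AV} I. Angiono, C. Vay, \emph{Super quantum groups of divided powers \`a la Lusztig}, arXiv:2611.26505.

\bibitem[ArG]{ArG} S. Arkhipov, D. Gaitsgory, \emph{Another realization of the category of modules over the small quantum group}, Adv. Math. 173 (2003).

\bibitem[BLS]{BLS} A. Barvels, S. Lentner, C. Schweigert, \emph{Partially dualized Hopf algebras have equivalent Yetter-Drinfel'd modules}, J. Algebra 430 (2015).

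\bibitem[BD]{BD} Y. Bespalov, B. Drabant, \emph{Hopf (bi-)modules and crossed modules in braided monoidal categories}, J. Pure Appl. Algebra 123 (1998).

\bibitem[BN]{BN} C.-G. Bontea, D. Nikshych, \emph{On the Brauer-Picard group of a finite symmetric tensor category}, J. Algebra 440 (2015).

\bibitem[Da]{Da} A. Davydov, \emph{Twisted derivations of Hopf algebras}, J. Pure Appl. Algebra 217 (2013).

\bibitem[DEN]{DEN} A. Davydov, P. Etingof, D. Nikshych, \emph{Autoequivalences of tensor categories attached to quantum groups at roots of 1}, Progr. Math. 326 (2018).

\bibitem[DN]{DN} A. Davydov, D. Nikshych, \emph{The Picard crossed module of a braided tensor category}, Algebra Number Theory 7 (2013).

\bibitem[EGNO]{EGNO} P. Etingof, S. Gelaki, D. Nikshych, V. Ostrik, \emph{Tensor categories}, Math. Surveys Monogr. 205, AMS, 2015.

\bibitem[ENO]{ENO} P. Etingof, D. Nikshych, V. Ostrik, \emph{On fusion categories}, Ann. of Math. 162 (2005).

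\bibitem[GHV]{GHV} M. Gra\~na, I. Heckenberger, L. Vendramin, \emph{Nichols algebras of group type with many quadratic relations}, Adv. Math. 227 (2011).

\bibitem[H]{H} I. Heckenberger, \emph{Classification of arithmetic root systems}, Adv. Math. 220 (2009).

\bibitem[HS]{HS} I. Heckenberger, H.-J. Schneider, \emph{Yetter-Drinfeld modules over bosonizations of dually paired Hopf algebras}, Adv. Math. 244 (2013).

\bibitem[LP]{LP} S. Lentner, J. Priel, \emph{Three natural subgroups of the Brauer-Picard group of a Hopf algebra with applications}, arXiv:1702.05133.

\bibitem[Li]{Li} V. Linchenko, \emph{Nilpotent subsets of Hopf module algebras}, in: Groups, rings, Lie and Hopf algebras, Kluwer, 2003.

\bibitem[L1]{L1} G. Lusztig, \emph{Modular representations and quantum groups}, Contemp. Math. 82 (1989).

\bibitem[L2]{L2} G. Lusztig, \emph{Quantum groups at roots of 1}, Geom. Dedicata 35 (1990).

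\bibitem[MO]{MO} S. Majid, R. Oeckl, \emph{Twisting of quantum differentials and the Planck scale Hopf algebra}, Comm. Math. Phys. 205 (1999).

\bibitem[Me]{Me} E. Meir, \emph{Geometric perspective on Nichols algebras}, J. Algebra 601 (2022).

\bibitem[MS]{MS} A. Milinski, H.-J. Schneider, \emph{Pointed indecomposable Hopf algebras over Coxeter groups}, Contemp. Math. 267 (2000).

\bibitem[Mo]{Mo} M. Mombelli, \emph{Module categories over pointed Hopf algebras}, Math. Z. 266 (2010).

\bibitem[S1]{S1} P. Schauenburg, \emph{Hopf bi-Galois extensions}, Comm. Algebra 24 (1996).

\bibitem[S2]{S2} P. Schauenburg, \emph{The monoidal center construction and bimodules}, J. Pure Appl. Algebra 158 (2001).

\end{thebibliography}

\end{document}
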